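\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bV}{\mathbb V}
\newcommand{\bW}{\mathbb W}
\newcommand{\bL}{\mathbb L}
\newcommand{\bE}{\mathbb E}
\newcommand{\bH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Br}{\mathrm{Br}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\SSup}{SS}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\disc}{disc}

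\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\title{On the superrigidity of period maps for ample linear systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be any smooth projective variety of dimension $n\ge2$, let $A$ be ample, and let $U$ be the space of smooth sections of $A^d$ for large $d$. We determine the irreducible local systems on $U$ of rank at most $\exp(cd^n)$. Up to a character, each is a summand of a tensor product of twisted vanishing cohomologies. The same holds in every rank for variations of Hodge structure of level less than $cd^n$ which are unipotent around the discriminant. The proof shows that the Fourier transform of such a local system is supported on a secant variety.

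It follows that, in this range, every nonconstant period map on $U$ has Hodge level at least $n-1$. The exponent $d^n$ is optimal for this statement. For simply connected $X$ we find all integral variations of level $n-1$ in the range, and we answer Farb's global rigidity question for the universal smooth divisor.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A theorem of Farb \cite{Far22} says that for $g\ge3$ and $h\le g$, the only nonconstant holomorphic map $\cM_g\to\cA_h$ is the one that sends a curve to its Jacobian. In \cite{Far24} he asked which other period maps of algebraic geometry are unique in this sense. Further cases, all concerning moduli of curves, are proved in \cite{Ser25,Zho26,Mor26}.

Such a statement has an analytic half and a group-theoretic half. The first is that a period map is determined by its monodromy. Ding, Si and Sun \cite{DSS26} study this under the name $h$-deformation rigidity, and establish it for the intermediate Jacobians of hypersurfaces. The second is to list the possible monodromy representations. They leave this open for hypersurfaces, and they point out that the same period maps exist for curves in a linear system on any surface.

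For $\cM_g$ the second half rests on the work of Franks--Handel and Korkmaz \cite{FH13,Kor23}. Kim and Wan \cite{KW26} have extended it to irreducible representations of dimension polynomial in $g$. Much less is known about the fundamental group of the space of smooth divisors in a linear system, whose study goes back to Dolgachev and Libgober \cite{DL81}. For $\bP^n$, L\"onne \cite{Lon09} gave a presentation, and Carlson and Toledo \cite{CT99} constructed representations from cyclic covers. We do not know of a published classification of its representations in large degree. This paper gives one for an arbitrary ambient variety, in a range which is exponential in the middle Betti number of the divisors.

Let $X$ be a smooth connected complex projective variety of dimension $n\ge2$, and let $L$ be a very ample line bundle. Put $S=H^0(X,L)$, and let $U\subset S$ consist of the sections $f$ whose zero scheme $X_f$ is a smooth divisor. Let $Y\subset S^*$ be the punctured cone over $X$. An irreducible local system $\bL$ on $Y$ has a scalar monodromy $\lambda$ along the fibers of $Y\to X$. Its \emph{Radon transform} $\cR(\bL)$ is the local system on $U$ with fibers
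\begin{equation}\label{eq:radon}
\cR(\bL)_f=
\begin{cases}
\ker\bigl(H^{n-1}(X_f,\bL)\to H^{n+1}(X,\bL)\bigr)&\text{if }\lambda=1,\\
H^n_c\bigl(X\setminus X_f,(1/f)^*\bL\bigr)&\text{if }\lambda\ne1.
\end{cases}
\end{equation}
In the first line $\bL$ descends to $X$. In the second, $1/f$ is a section of $Y$ over $X\setminus X_f$. For $X=\bP^n$ these are the primitive cohomology and the representations of Carlson and Toledo. Our main result says that they generate everything below an exponential bound.

\begin{thm}[=Theorem \ref{thm:main} and Lemma \ref{lem:grid}]\label{intro:main}
Let $L=H^d\otimes L_0$, with $H$ very ample, $L_0$ globally generated and $d\ge4n+8$. Put $m=\lfloor (d-8)/4n\rfloor^n$. Let $\bV$ be an irreducible complex local system on $U$.
\begin{enumerate}
\item If $\rk\bV\le 2^{(m-2)/4}$, then $\bV$ is a direct summand of
\[
\chi\otimes\cR(\bL_1)\otimes\cdots\otimes\cR(\bL_k),
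\]
where $\chi$ has rank one and $k\le\log_2\rk\bV$.
\item Suppose that $\bV$, of any rank, underlies a polarizable complex variation of Hodge structure of level less than $m$, with unipotent monodromy around the discriminant. Then the same holds with $\chi$ trivial and $k$ at most the level.
\end{enumerate}
\end{thm}

The \emph{level} of a variation is the largest difference $p-p'$ between indices of nonzero Hodge bundles. Theorem \ref{intro:main} constrains period maps to all targets at once.

\begin{thm}[=Theorem \ref{thm:level} and Corollary \ref{cor:targets}]\label{intro:level}
Let $A$ be ample. There is $c>0$ such that the following holds for $L=A^d$ and all large $d$.
\begin{enumerate}
\item A polarizable complex variation of Hodge structure on $U$ of rank at most $\exp(cd^n)$ with nonconstant period map has level at least $n-1$.
\item If $n\ge3$ and $2h\le\exp(cd^n)$, every holomorphic map $U\to\cA_h$ is constant.
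\item If $n\ge4$, every holomorphic map from $U$ to a locally symmetric variety $\cD/\Gamma$ with $\dim\Aut(\cD)\le\exp(cd^n)$ is constant.
\end{enumerate}
The upper bounds can be dropped when the monodromy around the discriminant is unipotent.
\end{thm}

Maps to quotients are always maps to the quotient stack. Let $\bH$ be the integral variation spanned by the vanishing cycles of $X_f$, modulo torsion. Write $\Lambda$ for its lattice and $\cD_\Lambda$ for its period domain. The next theorem settles the borderline level and answers Farb's question for these families.

\begin{thm}[=Theorem \ref{thm:rigid}]\label{intro:rigid}
In Theorem \ref{intro:level}, suppose that $X$ is simply connected.
\begin{enumerate}
\item Let $\bV$ be a polarizable integral variation on $U$ of level at most $n-1$ and rank at most $\exp(cd^n)$. On a finite cyclic cover of $U$, $\bV_\bQ$ is the sum of a constant variation and of copies of a Tate twist of $\bH_\bQ$.
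\item The period map of $\bH$ is the only nonconstant horizontal holomorphic map $U\to\cD_\Lambda/\Aut(\Lambda)$, up to a twist by $\pm1$ which does not change the map on points.
\end{enumerate}
\end{thm}

These statements pass by pullback to $U/\bC^*$ and to the moduli stacks of smooth hypersurfaces. They require large degree, so they do not cover cubic threefolds.

The proof uses no presentation of $\pi_1(U)$. A divisor with $m$ nodes gives $m$ commuting loops. In a representation of small rank, a counting argument and a computation at a $D_4$ singularity produce a vector which is sensitive to only $k$ of the nodes. We then show that this single vector forces the Fourier transform of the local system to be supported on the $k$th secant variety of $X$. A simple perverse sheaf of this kind occurs in a convolution of $k$ sheaves on the cone, and the Fourier transform turns convolution into tensor product.

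Several ideas have earlier sources. Counting by permuting commuting twists, and passing to a last nonzero product of the operators $t-1$, are used for mapping class groups in \cite{KW26}. The link between the Fourier transform and Lefschetz theory is due to Brylinski \cite{Bry86}. Secant varieties of curves occur as supports of Fourier transforms in work of Ionov \cite{Ion24}. Our extension argument follows the principle that microlocal morphisms extend across codimension two \cite{KK81,KV14}. The passage from monodromy to period maps follows an argument of Hain recorded in \cite{Far22}.

\subsection*{Organization of the paper}
In \S\ref{sec:prelim} we set up linear systems, the Fourier transform and the Hodge-theoretic input. The group theory is done in \S\ref{sec:leading}, and Theorem \ref{intro:main} is proved in \S\ref{sec:super}. The applications to period maps are in \S\ref{sec:period}. Sharpness and open problems are discussed in \S\ref{sec:discussion}.

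\section{Preliminary}\label{sec:prelim}

\subsection{Basics on linear systems}
Write $\Delta=S\setminus U$ for the discriminant. By a singular point of $f\in S$ we mean a point where its $1$-jet vanishes.

\begin{defn}
Let $r\ge3$. A finite set $Z\subset X$ is \emph{$r$-free} if the map $S\to\bigoplus_{z\in Z'}L/\fm_z^{r+1}L$ is surjective whenever $Z'$ is obtained from $Z$ by adding at most two points. For $m\ge1$, we call $L$ \emph{$m$-positive} if a general set of $m$ points is $3$-free.
\end{defn}

\begin{lem}\label{lem:grid}
Let $L=H^d\otimes L_0$, with $H$ very ample and $L_0$ globally generated. If $a\ge1$ and $d\ge(r+1)(na+2)$, then a general set of $a^n$ points is $r$-free.
\end{lem}

\begin{proof}
Choose a finite morphism $X\to\bP^n$ given by sections of $H$, and a set $Z\subset X$ mapping bijectively to the grid $\{1,\dots,a\}^n\subset\bC^n$. For arbitrary $y_1,y_2\in X$, write the cycle $Z+y_1+y_2$ as $\sum\mu_xx$, and put $\mathcal I=\prod\fm_x^{(r+1)\mu_x}$. We claim that $S$ surjects onto $L/\mathcal IL$.

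Fix $x$ with $\mu_x>0$. If $x\in Z$, then $Z\setminus\{x\}$ is covered by $n(a-1)$ hyperplanes of the grid which miss $x$. If $x\notin Z$, then $Z$ is covered by at most $na$ members of $|H|$ which miss $x$. Add one member through each $y_i\ne x$. This gives a section $u$ of $H^{na+2-\mu_x}$ with $u(x)\ne0$, vanishing to order at least $\mu_{x'}$ at every $x'\ne x$. The multiples of $u^{r+1}$ in $S$ give the whole summand of $L/\mathcal IL$ at $x$ and vanish in the others. This proves the claim.

Let $Z_\nu\to Z$, and enlarge each $Z_\nu$ by at most two points to $Z'_\nu$. After passing to a subsequence, the $r$th infinitesimal neighborhoods of $Z'_\nu$ converge in the Hilbert scheme. The limit ideal contains one of the ideals $\mathcal I$ above. So $S$ surjects onto the limit scheme, and hence onto the nearby ones. Thus all tuples near $Z$ are $r$-free. The condition is constructible, so it holds generically.
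\end{proof}

From now on $L$ is $m$-positive. We use two consequences of freeness throughout.

First, let $Z$ be a subset of an $r$-free set, possibly with one point added. Then any $r$-jets along $Z$ are realized by a section with no singular point outside $Z$. Indeed, a further singular point imposes $n+1$ conditions and has $n$ parameters.

Second, suppose that $f$ has isolated singularities and that a linear subsystem through $f$ surjects onto the sum of the Tjurina algebras at some of them. Then, near $f$, it maps submersively to the product of their miniversal bases \cite{Loo84}. The local fundamental group of a discriminant complement is $\bZ$ for a node, the braid group $\Br_3=\langle t,s\mid tst=sts\rangle$ for an $A_2$ singularity, and the Artin group of type $D_4$ for a $D_4$ singularity \cite{Bri71}.

In particular $\Delta$ is an irreducible hypersurface. So $H_1(U,\bZ)=\bZ$, and a rank one local system can have any monodromy around $\Delta$.

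\begin{lem}\label{lem:codim}
Let $1\le k\le m$. Outside a closed subset of $X^k$ of codimension at least two, the $k$ points are distinct, their $3$-jets are independent, and some section has nodes at these points and no other singularity.
\end{lem}

\begin{proof}
The conclusion holds for a tuple of distinct points as soon as some $k-1$ of them form a $3$-free set. An irreducible divisor in $X^k$ dominates $X^{k-1}$ under at least one of the $k$ projections. It is not a diagonal, since $n\ge2$. So the conclusion holds at the general point of every divisor.
\end{proof}

\subsection{Basics on the Fourier transform}\label{ss:fourier}
All sheaves have complex coefficients. A constructible complex on $S$ is \emph{monodromic} if its cohomology is locally constant on the orbits of $\bC^*$. We write $\widehat\cF$ for its Fourier--Sato transform on $S^*$, shifted by $[\dim S]$. We identify both $T^*S$ and $T^*S^*$ with $S\times S^*$, and write $\SSup$ for the singular support. We need the following facts from \cite{Bry86,KS90}.
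\begin{enumerate}
\item[(F1)] The transform is an equivalence which preserves perversity, and $\SSup(\widehat\cF)=\SSup(\cF)$ \cite[3.7.9, 5.5.5, 10.3.18]{KS90}.
\item[(F2)] Up to a shift, it exchanges tensor product and additive convolution with compact supports \cite[3.7.14, 3.7.15]{KS90}.
\item[(F3)] For $\xi\in S^*\setminus\{0\}$, the vanishing cycle functor
\[
\phi_\xi\cF=R\Gamma_{\{\operatorname{Re}\xi\ge0\}}(\cF)|_{\ker\xi}
\]
is exact on perverse sheaves. It is the restriction of the microlocalization $\mu_{\ker\xi}\cF$ to $\ker\xi\times\{\xi\}$. In particular it is supported on $\{f:(f,\xi)\in\SSup(\cF)\}$ \cite[8.6.3, 10.3.13]{KS90}.
\end{enumerate}
By base change in the definition of the transform, the costalk of $\widehat\cF$ at $\xi$ is $R\Gamma_{\{\operatorname{Re}\xi\ge0\}}(S,\cF)[-\dim S]$. The global sections of a conic complex agree with its stalk at the origin. Hence, for monodromic $\cF$,
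\begin{equation}\label{eq:costalk}
i_\xi^!\widehat\cF\cong R\Gamma(\ker\xi,\phi_\xi\cF)[-\dim S].
\end{equation}

\subsection{Construction of Radon transforms}
The cone $Y$ is the complement of the zero section in $L^{-1}$. A point $y\in Y$ over $x$ is the linear form $f\mapsto\langle y,f(x)\rangle$. The conormal space of $Y$ at $y$ consists of the sections singular at $x$.

Let $\bL$ be an irreducible local system on $Y$. Then $\IC(\bL)$ is a simple monodromic perverse sheaf on $S^*$. By (F1), its inverse Fourier transform restricts on $U$ to $\cR(\bL)[\dim S]$, where $\cR(\bL)$ is a local system which is irreducible or zero. We take this as the definition. Computing the transform first along the fibers of $L^{-1}$ gives \eqref{eq:radon}; see \cite[\S9]{Bry86}. For $\lambda=1$ one also uses the hard Lefschetz theorem for semisimple local systems \cite{Sim92}.

\subsection{Basics on variations of Hodge structure}
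All variations are polarizable.
\begin{enumerate}
\item[(H1)] A complex variation on a smooth quasi-projective variety is a sum $\bigoplus\bV_i\otimes M_i$, where the $\bV_i$ are variations with distinct irreducible local systems and the $M_i$ are constant. An irreducible local system underlies at most one variation, up to a shift of indices \cite[1.12, 1.13]{Del87}.
\item[(H2)] For a complex variation of level $\ell$ on a punctured disc, the Jordan blocks of the monodromy have size at most $\ell+1$. For an integral variation the eigenvalues are roots of unity \cite{Sch73,SS22}.
\end{enumerate}

\section{Leading vectors in representations of $\pi_1(U)$}\label{sec:leading}

\subsection{Subgroups attached to nodes}
Fix a $3$-free set $\{x_1,\dots,x_m\}$ and put $[m]=\{1,\dots,m\}$. For $K\subset[m]$, let $S_K\subset S$ be the linear space of sections singular at $x_j$ for all $j\in K$. Let $S_K^\circ$ consist of those with nodes at these points and no other singularity. Thus $S_\emptyset^\circ=U$. The complement $S_K\setminus S_K^\circ$ has the following irreducible components, all divisors:
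\begin{itemize}
\item the closure $D_K$ of the locus where there is a further singular point;
\item for $j\in K$, the locus $C_j$ where the Hessian at $x_j$ is degenerate.
\end{itemize}

Fix $f_c\in S_{[m]}$ with an $A_2$ singularity at each $x_i$ and no other singularity, and fix $f_0\in S_{[m]}^\circ$ close to $f_c$. Choose sections $e_i$ whose $3$-jet is $1$ at $x_i$, in a local trivialization of $L$, and $0$ at the other points. The base point of $S_K^\circ$ is $f_0+\varepsilon\sum_{i\notin K}e_i$, with $\varepsilon>0$ small.

For $K'\subset K$, adding $\varepsilon\sum_{i\in K\setminus K'}e_i$ to a loop defines a homomorphism $\pi_1(S_K^\circ)\to\pi_1(S_{K'}^\circ)$. These are compatible with composition. Let $G_K$ be the image of $\pi_1(S_K^\circ)$ in $\pi_1(U)$, so that $G_K\subset G_{K'}$. Let $t_i$ be the loop which rotates the coefficient of $e_i$.

Along $S_K^\circ$ the discriminant has normal crossings, with branches defined by the critical values near the $x_j$. So the complement of $\Delta$ in a tubular neighborhood of $S_K^\circ$ has fundamental group
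\begin{equation}\label{eq:tube}
\pi_1(S_K^\circ)\times\langle t_j:j\in K\rangle .
\end{equation}
In particular, $G_K$ commutes with $t_j$ for $j\in K$.

The local fundamental group of $U$ at $f_c$ is $\Br_3^m$. Let $\Gamma_i\subset\pi_1(U)$ be the image of its $i$th factor. We choose $s_i$ so that $t_i,s_i$ are standard generators of this factor. The groups $\Gamma_i$ commute with one another.

Consider a section in $S_K$ with nodes at the $x_j$, $j\in K$, whose other singularities are one node, two nodes, or one $A_2$ point. Transport standard generators of the local fundamental group of $S_K^\circ$ to the base point along any path. We call their images a \emph{meridian}, a \emph{nodal pair}, or a \emph{cuspidal pair} of $G_K$, respectively. Pairs are ordered.

A meridian of $G_K$ is also a meridian of $G_{K'}$ for $K'\subset K$. For $i\notin K$, the elements $t_i$ and $s_i$ are meridians of $G_K$ and form a cuspidal pair. If $\tau$ is a meridian of $G_{K\cup\{i\}}$, then $(t_i,\tau)$ is a nodal pair of $G_K$.

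\begin{lem}\label{lem:groups}
Let $K\subsetneq[m]$.
\begin{enumerate}
\item Any two meridians of $G_K$ are conjugate in $G_K$. So are any two nodal pairs, and any two cuspidal pairs.
\item There are $s,t,t',t''\in G_K$ such that any two of $t,t',t''$ form a nodal pair and each of them forms a cuspidal pair with $s$.
\item $G_{[m]}$ is generated by its meridians and by elements of $G_{[m]}\cap\Gamma_1\cdots\Gamma_m$.
\item $G_K$ is generated by $G_{[m]}$ and the $\Gamma_i$ with $i\notin K$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Consider the sections of the given type, together with an ordering of their extra singular points. By freeness, they form a Zariski open subset of a bundle with irreducible fibers over the space of positions of these points. So they form a connected variety, along which the pair $(S_K,D_K)$ is locally a product. Transport along it matches the ordered branches, and hence the generators in the first two cases. In the third case it gives an automorphism of $\Br_3$ preserving the exponent sum. Such an automorphism is inner \cite{DG81}.

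(2) Take a section with nodes along $K$ and one further singularity, of type $D_4$. Use the standard generators of the Artin group. This needs $n\ge2$.

(3) The meridians generate the kernel of
\[
\pi_1(S_{[m]}^\circ)\longrightarrow\pi_1\Bigl(S_{[m]}\setminus\bigcup_iC_i\Bigr)=\pi_1(\mathrm{GL}_n/\mathrm O_n)^m=\bZ^m .
\]
The target is generated by loops around the $C_i$, which can be taken near $f_c$.

(4) Consider the subgroup of $\pi_1(S_K^\circ)$ generated by the image of $\pi_1(S_{[m]}^\circ)$ and by the loops $t_i,s_i$ for $i\notin K$. We show that the corresponding connected covering of $S_K^\circ$ is trivial.

It has a section over the part of $S_K^\circ$ lying in a tubular neighborhood of $S_{[m]}^\circ$. At a general point of $D_{[m]}$, or of $C_j\subset S_{[m]}$ with $j\in K$, the local fundamental group of $S_K^\circ$ is generated by the $t_i$, $i\notin K$, and a loop in $S_{[m]}^\circ$. At a general point of $C_l\subset S_{[m]}$ near $f_c$, with $l\notin K$, it is generated by these $t_i$ and $s_l$. So the section extends near all these points. By local triviality it extends along a dense Zariski open subset of each of these divisors.

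The section is therefore defined on $\Omega\cap S_K^\circ$, where $\Omega$ is an open subset of $S_K$ which contains $S_{[m]}$ minus a cone of codimension at least two. The unit sphere of a general $2$-plane in $S_{[m]}$ lies in $\Omega$. So does the unit sphere of every nearby $2$-plane $P\subset S_K$. For general $P$, the map $\pi_1(P\cap S_K^\circ)\to\pi_1(S_K^\circ)$ is surjective by Zariski's theorem. Since $P\cap S_K^\circ$ retracts onto its intersection with the sphere, the covering is trivial.
\end{proof}

By (1), some element of $G_{[m]\setminus\{i,i'\}}$ exchanges $t_i$ and $t_{i'}$. Hence \emph{every permutation of $t_1,\dots,t_m$ is induced by a conjugation in $\pi_1(U)$.}

\subsection{Two computations}
For operators $t,s$ satisfying the braid relation, put
\[
\eta(t,s)=(t-1)(s-1)+t,\qquad
\theta(t,s)=\eta(t,s)(t-1)=tst-ts-st+t+s-1 .
\]
Then $\theta(t,s)=\theta(s,t)$. For $q\in\bC^*$, let $P_q$ be the Burau representation of $\Br_3$, with basis $\delta,\delta'$ and
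\[
t\delta=q\delta,\qquad (t-1)\delta'=-q\delta,\qquad (s-1)\delta=\delta',\qquad s\delta'=q\delta' .
\]

\begin{lem}\label{lem:burau}
Let $w$ be a vector in a representation of $\Br_3$ with $tw=qw$ and $\eta(t,s)w=0$. Then $\delta\mapsto w$, $\delta'\mapsto(s-1)w$ is an equivariant map from $P_q$.
\end{lem}

\begin{proof}
Put $w'=(s-1)w$. The hypothesis gives $(t-1)w'=-qw$ and $\theta(t,s)w=0$. By the symmetry of $\theta$,
\[
0=\eta(s,t)w'=-qw'+sw'.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:D4}
Let $K\subsetneq[m]$, and let $M$ be a representation of $G_K$ on which $(t-1)(t'-1)=0$ for all nodal pairs. Then, for every cuspidal pair $(t,s)$, the subspace $\theta(t,s)M$ is fixed pointwise by $t$ and $s$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:groups}(1) we may take $s,t,t',t''$ as in Lemma \ref{lem:groups}(2). Let $E,E',E''$ be the images of $\theta(t,s)$, $\theta(t',s)$, $\theta(t'',s)$. Since $E\subset(t-1)M$, it is fixed pointwise by $t'$ and $t''$.

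Conjugation by $tst'$ sends $(t,s)$ to $(s,t')$. So $E'=tst'E=tsE$, and likewise $E''=tsE$. Thus $E'=E''$, and by symmetry $E=E'$. Hence $E\subset(t'-1)M$ is fixed pointwise by $t$. Finally, conjugation by $tst$ exchanges $t$ and $s$. So $tst$ preserves $E$, and $s$ also fixes $E$ pointwise.
\end{proof}

\subsection{Existence of leading vectors}
Let $V$ be a nonzero finite-dimensional representation of $\pi_1(U)$.

\begin{defn}
Let $K\subsetneq[m]$. A nonzero $w\in V$ is a \emph{leading vector of type $K$} if:
\begin{enumerate}
\item[(a)] $\Gamma_i$ fixes $w$ for $i\notin K$;
\item[(b)] for $j\in K$, we have $\eta(t_j,s_j)w=0$ and $t_jw=q_jw$ for some $q_j\in\bC^*$;
\item[(c)] $G_K$ preserves the line $\bC w$.
\end{enumerate}
\end{defn}

For $I,J\subset[m]$, put
\[
N_J=\prod_{j\in J}(t_j-1),\qquad V_I=\{v\in V: t_iv=v\text{ for all }i\notin I\}.
\]
By Lemma \ref{lem:burau}, conditions (a) and (b) give a $\Br_3^m$-equivariant map
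\begin{equation}\label{eq:burau}
\textstyle\bigotimes_{j\in K}P_{q_j}\longrightarrow V,\qquad \bigotimes\delta\longmapsto w .
\end{equation}
Since $(t-1)P_q=\bC\delta$, the operator $N_K$ maps its image onto $\bC w$.

\begin{pro}\label{pro:leading}
Let $J\subset I\subset[m]$ with $J\ne[m]$. Suppose that
\begin{equation}\label{eq:stop}
N_JV_I\ne0,\qquad N_{J\cup\{i\}}V_{I\cup\{i\}}=0\quad\text{for all }i\notin J .
\end{equation}
Then $V$ has a leading vector of some type $K\subset J$.
\end{pro}

\begin{proof}
Put $W=N_JV_I$. Let $i\notin J$ and $g\in G_{[m]\setminus\{i\}}$. Then $g$ commutes with $N_J$, and $g^{-1}V_I\subset V_{I\cup\{i\}}$. So $g(t_i-1)g^{-1}W=0$. By Lemma \ref{lem:groups}(1), every meridian of $G_{[m]\setminus\{i\}}$ fixes $W$ pointwise. In particular,
\begin{equation}\label{eq:fix}
\text{the $\Gamma_i$ with $i\notin J$, and all meridians of $G_{[m]}$, fix $W$ pointwise.}
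\end{equation}

Let $j\in J$. The group $G_{[m]\setminus\{j\}}$ preserves $M_j=N_{J\setminus\{j\}}V_I$, and $(t_j-1)M_j=W$. Each of its nodal pairs is conjugate to $(t_j,\tau)$ with $\tau$ a meridian of $G_{[m]}$. By \eqref{eq:fix}, Lemma \ref{lem:D4} applies to $M_j$. With $\eta_j=\eta(t_j,s_j)$, we conclude that $\eta_jW=\theta(t_j,s_j)M_j$ lies in $W$ and is fixed pointwise by $\Gamma_j$.

Choose $K\subset J$ minimal such that the space $W'\subset W$ of vectors fixed by all $\Gamma_i$, $i\in J\setminus K$, is nonzero. For $j\in K$, the space $\eta_jW'$ lies in $W'$ and is fixed by $\Gamma_j$. It is zero by minimality. The commuting operators $t_j$, $j\in K$, preserve $W'$. A common eigenvector $w\in W'$ satisfies (a) and (b).

An element of $G_{[m]}\cap\Gamma_1\cdots\Gamma_m$ preserves the image of \eqref{eq:burau} and commutes with $N_K$. So it preserves $\bC w$. By \eqref{eq:fix} and Lemma \ref{lem:groups}(3), the whole of $G_{[m]}$ preserves $\bC w$. Now (c) follows from (a) and Lemma \ref{lem:groups}(4).
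\end{proof}

\begin{pro}\label{pro:exist}\leavevmode
\begin{enumerate}
\item If $\dim V\le2^{(m-2)/4}$, then a twist of $V$ by a character has a leading vector of type $K$ with $|K|\le\log_2\dim V$.
\item If $V$ underlies a complex variation of level $\ell<m$ and the $t_i$ are unipotent, then $V$ has a leading vector of type $K$ with $|K|\le\ell$.
\end{enumerate}
\end{pro}

\begin{proof}
(1) Put $\ell=\lfloor\log_2\dim V\rfloor$, so that $m\ge4\ell+2$. Take a common eigenvector of the $t_i$. Choose a maximal collection of $p$ disjoint pairs of indices whose two eigenvalues differ. Exchanging the members of some of the pairs produces $2^p$ different joint eigenvalues, so $p\le\ell$. The unpaired indices all have the same eigenvalue. After a twist we may assume that it is $1$. Then $V_I\ne0$ for some $I$ with $|I|\le2\ell$.

Start from this $I$ and $J=\emptyset$. As long as some $i\notin J$ satisfies $N_{J\cup\{i\}}V_{I\cup\{i\}}\ne0$, add $i$ to both sets. We claim that the process stops with $|J|\le\ell$. Proposition \ref{pro:leading} then applies.

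Otherwise we reach $|J|=\ell+1$ and $|I|\le3\ell+1$. Choose an injection $j\mapsto j'$ of $J$ into $[m]\setminus I$, and $v\in V_I$ with $N_Jv\ne0$. For $T\subset J$, let $\pi_T$ be the product of the transpositions $(j\ j')$ for $j\in T$, and let $g_T\in\pi_1(U)$ induce it. Then $g_Tv\in V_{\pi_T(I)}$ and $N_{\pi_T(J)}g_Tv\ne0$. For $T'\ne T$, the set $\pi_T(J)$ is not contained in $\pi_{T'}(I)$, so $N_{\pi_T(J)}g_{T'}v=0$. Hence the $2^{\ell+1}$ vectors $g_Tv$ are linearly independent, which is impossible.

(2) Apply (H2) to the discs $f_0+\sum z^{a_i}e_i$. We get $(\sum a_i\log t_i)^{\ell+1}=0$ for all positive integers $a_i$. So $N_J=0$ whenever $|J|>\ell$. Now \eqref{eq:stop} holds for $I=[m]$ and a maximal $J$ with $N_J\ne0$.
\end{proof}

\section{Superrigidity}\label{sec:super}

\begin{thm}\label{thm:main}
Let $L$ be $m$-positive, and let $\bV$ be an irreducible local system on $U$.
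\begin{enumerate}
\item If $\rk\bV\le2^{(m-2)/4}$, then $\bV$ is a direct summand of $\chi\otimes\bigotimes_{i=1}^k\cR(\bL_i)$. Here $\chi$ has rank one, the $\bL_i$ are irreducible local systems on $Y$, and $k\le\log_2\rk\bV$.
\item If $\bV$ underlies a complex variation of level $\ell<m$ and is unipotent around $\Delta$, the same holds with $\chi$ trivial and $k\le\ell$.
\end{enumerate}
\end{thm}

\subsection{Secant varieties}
For $1\le k\le m$, let $\sigma:Y^k\to S^*$ be the addition map, and let $\Sigma_k$ be the closure of its image. Let $\cN_k\subset S\times S^*$ be the conormal variety of $\Sigma_k$. Over a tuple with independent $1$-jets, $\sigma$ is an immersion. The annihilator of its tangent space consists of the sections singular at the $k$ points. So $\dim\Sigma_k=k(n+1)$.

Let $\iota:U\to S$ be the inclusion. For a local system $\bV$, put
\[
\cF=R\iota_*\bV[\dim S],\qquad \cM=\iota_{!*}\bV[\dim S]\subset\cF .
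\]
Both are monodromic perverse sheaves. Their singular supports lie in a fixed algebraic Lagrangian subvariety of $S\times S^*$, conic in both factors and independent of $\bV$. Choose a Whitney stratification of $S^*$, compatible with the $\Sigma_k$, whose conormal bundles contain this subvariety. We obtain a dense open subset $\Sigma_k^\circ$ of the smooth locus of $\Sigma_k$, independent of $\bV$, with two properties \cite[\S\S8.3--8.5]{KS90}:
\begin{itemize}
\item over $\Sigma_k^\circ$, the singular support of $\widehat\cF$ lies in $\cN_k$;
\item the $!$-restriction of $\widehat\cF$ to $\Sigma_k^\circ$ has locally constant cohomology.
\end{itemize}

We now take the points $x_1,\dots,x_m$ of \S\ref{sec:leading} to be general. Then, for each nonempty $K\subset[m]$ with $|K|=k$, we can choose
\[
\xi=\sum_{j\in K}y_j\in\Sigma_k^\circ,\qquad y_j\in Y\text{ over }x_j .
\]
The fiber of $\cN_k$ over $\xi$ is $S_K$. Put $e=\dim S_K=\dim S-\dim\Sigma_k$.

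\subsection{Two local lemmas}

\begin{lem}\label{lem:clean}
Let $\cP$ be a perverse sheaf on a neighborhood in $S$ of a point $f\in S_K$. Suppose that $\SSup(\cP)\subset\cN_k$ near $(f,\xi)$. Then, near $f$, $\phi_\xi\cP$ is a local system on $S_K$ placed in degree $-e$.
\end{lem}

\begin{proof}
The conormal bundle of $\ker\xi$ is $\ker\xi\times\bC\xi$. The projection $\cN_k\to\Sigma_k$ is a submersion over $\Sigma_k^\circ$. So, near $(f,\xi)$, the two Lagrangians meet cleanly along $S_K\times\bC\xi$. The singular support of $\mu_{\ker\xi}\cP$ lies in the normal cone of $\SSup(\cP)$ along $\ker\xi\times\bC\xi$ \cite[6.4.1]{KS90}. For a clean intersection of Lagrangians, the normal cone is the conormal bundle of the intersection. Hence $\mu_{\ker\xi}\cP$ is supported on $S_K\times\bC\xi$ and is locally constant there. Now apply (F3).
\end{proof}

\begin{lem}\label{lem:cusp}
Let $\cQ_q$ be the intermediate extension of $P_q$ to the miniversal base $\bC^2$ of the $A_2$ singularity. Then $\SSup(\cQ_q)$ lies in the union of the zero section and the conormal variety of the discriminant curve.
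\end{lem}

\begin{proof}
We must exclude the cotangent fiber at the origin. Write the curve as $4b^3+27c^2=0$. The covector $db$ is not a limit of conormals, so the multiplicity of this fiber is $\dim(\phi_b\cQ_q)_0$.

Let $\cQ'$ be the derived direct image to $\bC^2$ of $\cQ_q|_{\bC^2\setminus0}$. Then $\cQ_q$ embeds in ${}^p\cH^0\cQ'$, so it suffices to show that $(\phi_b\cQ')_0=0$. The costalk of $\cQ'$ at $0$ vanishes. The variation map therefore identifies $(\phi_b\cQ')_0$, up to a shift, with the compactly supported cohomology of $\cQ_q$ on the line $b=1$.

This line meets the curve transversally in two points, with monodromies $t$ and $s$. On it, $\cQ_q$ is a shift of the ordinary direct image sheaf of $P_q$. This sheaf has $H^0_c=0$. Its $H^2_c$ is the space of coinvariants of $P_q$, which is zero. Its Euler characteristic is $2-\rk(t-1)-\rk(s-1)=0$. So $H^1_c=0$ as well.
\end{proof}

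\subsection{The support of the Fourier transform}

\begin{pro}\label{pro:support}
Suppose that $\bV$ is irreducible and has a leading vector $w$ of type $K$, with $k=|K|\ge1$. Then the support of $\widehat\cM$ is $\Sigma_k$.
\end{pro}

\begin{proof}
Put $\Phi=\phi_\xi\cF$. By (F1), (F3) and the choice of $\xi$, this is a perverse sheaf supported on $S_K$. We construct a nonzero global section of its lowest cohomology sheaf $\cH=\cH^{-e}\Phi$.

\emph{Step 1: a line in $\cH$ over $S_K^\circ$.}
Let $f\in S_K^\circ$. Near $f$, the discriminant has $k$ transversal branches, with conormal directions $y_j$. Let $\Delta_k$ be their intersection. The only component of $\SSup(\cF)$ through $(f,\xi)$ is the conormal bundle of $\Delta_k$, which agrees with $\cN_k$ near this point. By Lemma \ref{lem:clean}, $\cH$ is a local system on $S_K^\circ$.

By \eqref{eq:tube} and conditions (b) and (c), the line $\bC w$ defines a rank one subsystem $\bW\subset\bV$ on the complement of $\Delta$ in a tubular neighborhood of $S_K^\circ$. The functors $R\iota_*$ and $\phi_\xi$ are exact on perverse sheaves. So we obtain a subsystem
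\[
\cE=\cH^{-e}\phi_\xi\bigl(R\iota_*\bW[\dim S]\bigr)\subset\cH|_{S_K^\circ}.
\]
It has rank one. Indeed, the conormal bundle of $\Delta_k$ has multiplicity one for $R\iota_*\bW[\dim S]$. At $(f,\xi)$ this sheaf is therefore microlocally isomorphic to the constant perverse sheaf on $\Delta_k$ \cite[6.6.1]{KS90}. By the clean intersection in Lemma \ref{lem:clean}, $\xi|_{\Delta_k}$ is a Morse--Bott function with critical manifold $S_K$, so its vanishing cycles have rank one.

\emph{Step 2: extension near $f_c$.}
A small neighborhood $B$ of $f_c$ in $S$ maps submersively to the product of the miniversal bases at the points $x_j$, $j\in K$. Let $\cP$ be the perverse pullback of $\boxtimes_{j\in K}\cQ_{q_j}$. By adjunction, \eqref{eq:burau} gives a morphism $\cP\to\cF|_B$.

By Lemma \ref{lem:cusp}, a covector in $\SSup(\cP)$ over $f$ is a linear combination of evaluations at singular points of $f$, at most one near each $x_j$, $j\in K$. So $\SSup(\cP)\subset\cN_k$ near $(f_c,\xi)$. By Lemma \ref{lem:clean}, $\phi_\xi\cP$ is a constant sheaf on $B\cap S_K$, in degree $-e$.

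On a disc transversal to the cuspidal curve, with monodromy $t$, the quotient of the derived direct image of $P_q$ by its intermediate extension is the skyscraper sheaf $P_q/(t-1)P_q$. As $\delta\in(t-1)P_q$, the direct image of $\bC\delta$ lies in the intermediate extension. Taking external products, we see that near the base point of $S_K^\circ$ the inclusion $R\iota_*\bW[\dim S]\to\cF$ factors through $\cP$. Hence a nonzero local section of $\cE$ extends to a section of $\cH$ over $B\cap S_K$.

\emph{Step 3: extension to $S_K$.}
The point $f_c$ lies on every $C_j$. It also lies on $D_K$, because $K\ne[m]$. By Step 2, $\cE$ has trivial monodromy around each of these divisors. As $S_K$ is a vector space, $\cE$ is constant. We obtain a nonzero section $u$ of $\cH$ over $S_K^\circ\cup(B\cap S_K)$.

Let $Z\subset S_K$ be closed analytic of codimension $a$. Since $\Phi$ is perverse, $R\Gamma_Z\Phi$ is concentrated in degrees at least $-e+a$. The case $a=1$ shows that $\cH$ embeds in the direct image of $\cH|_{S_K^\circ}$. The image of $u$ in the quotient has algebraic support. This support misses $f_c$, so it contains none of the divisors $C_j$ and $D_K$. It therefore has codimension at least two, and the case $a\ge2$ shows that $u$ extends across it. Thus
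\[
H^{-e}(S_K,\Phi)\ne0 .
\]

\emph{Step 4: conclusion.}
Put $z=\dim\Sigma_k$. By \eqref{eq:costalk}, $H^z(i_\xi^!\widehat\cF)\ne0$. Let $i$ be the inclusion of $\Sigma_k$ in $S^*$. The complex $i^!\widehat\cF$ is locally constant on the manifold $\Sigma_k^\circ$, so it has nonzero cohomology in degree $-z$ there. Hence ${}^p\cH^0i^!\widehat\cF\ne0$, and $\widehat\cF$ has a nonzero subobject supported on $\Sigma_k$.

The only simple subobject of $\cF$ is $\cM$. So the only simple subobject of $\widehat\cF$ is $\widehat\cM$, and it is supported on $\Sigma_k$.

Conversely, the multiplicity of the conormal bundle of $\Delta_k$ for the intermediate extension $\cM$ is the rank of $N_K$, by the description of perverse sheaves along a normal crossing divisor \cite{GGM85}. This is nonzero, since $w\in N_KV$. So $\cN_k\subset\SSup(\widehat\cM)$, and the support is all of $\Sigma_k$.
\end{proof}

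\subsection{Proof of the main theorem}

\begin{pro}\label{pro:tensor}
If $\bV$ is irreducible and has a leading vector of type $K$, with $|K|=k$, then $\bV$ is a direct summand of $\cR(\bL_1)\otimes\cdots\otimes\cR(\bL_k)$ for some irreducible $\bL_i$.
\end{pro}

\begin{proof}
If $k=0$, conditions (a) and (c) show that $\bV$ is trivial. Let $k\ge1$. By Proposition \ref{pro:support}, $\widehat\cM=\IC(\bE)$ for an irreducible local system $\bE$ on a dense open subset of $\Sigma_k$.

We claim that $\sigma^*\bE$ extends to a local system on $Y^k$. It suffices to show that its monodromy around each irreducible divisor $D\subset Y^k$ is trivial. Let $y$ be a general point of $D$. By Lemma \ref{lem:codim}, $\sigma$ is an immersion at $y$, and some $f\in S$ has nodes at the $k$ underlying points and no other singularity. As in Step 1 above, $\SSup(\cM)$ has at most one analytic branch through $(f,\sigma(y))$.

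Near $\sigma(y)$, the intersection complex $\widehat\cM$ is a direct sum over the analytic branches of $\Sigma_k$. One of them is the smooth germ $\sigma(Y^k,y)$. If the monodromy around $D$ were nontrivial, the singular support would contain both the conormal bundle of this germ and that of $\sigma(D,y)$. Both pass through $(f,\sigma(y))$. This contradiction proves the claim.

An irreducible subsystem of the extension has the form $\bL_1\boxtimes\cdots\boxtimes\bL_k$. Over a dense open subset of $\Sigma_k$, the addition map on $\overline Y{}^k$ is finite \'etale and its fibers lie in $Y^k$. There $\bE$ is a quotient of the direct image of $\bL_1\boxtimes\cdots\boxtimes\bL_k$. So $\widehat\cM$ is a composition factor of ${}^p\cH^0$ of the convolution of the sheaves $\IC(\bL_i)$.

By (F1) and (F2), $\bV$ is a composition factor of $\bigotimes_i\cR(\bL_i)$. In characteristic zero, a tensor product of semisimple representations is semisimple. So $\bV$ is a direct summand.
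\end{proof}

Theorem \ref{thm:main} follows from Propositions \ref{pro:exist} and \ref{pro:tensor}. Together with Lemma \ref{lem:grid} for $r=3$, it gives Theorem \ref{intro:main}.

\section{Rigidity of period maps}\label{sec:period}

\subsection{A lower bound for the level}
We use a variant of an example of Malgrange \cite{Mal73}, the singularity
\[
g=(z_1\cdots z_n)^3+z_1^{3n+1}+\cdots+z_n^{3n+1}.
\]
It is convenient and nondegenerate for its Newton polyhedron. For such a singularity and $\zeta\ne1$, the number of Jordan blocks of size $n$ and eigenvalue $\zeta$ in the Milnor monodromy is the number of vertices in the open orthant whose lattice distance $a$ from the origin satisfies $\zeta^a=1$ \cite[Theorem 1.1]{MT14}. The vertex $(3,\dots,3)$ gives such a block for each primitive cube root of unity.

Let $F$ be the Milnor fiber of $g$ in a Milnor ball $\mathbb B$, and let $\Pi$ be the local fundamental group of the complement of its discriminant. Put $E_1=H_{n-1}(F,\bC)$. For $\lambda\ne1$, let $E_\lambda$ be the $n$th homology of $\mathbb B\setminus F$ with coefficients in the rank one local system of monodromy $\lambda$. Ordinary and twisted Picard--Lefschetz theory give the following \cite{Loo84,Giv88}; see also \cite{Shi96,CT99}.
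\begin{itemize}
\item $E_\lambda$ is spanned by vanishing cycles, which are conjugate under $\Pi$ up to scalars. Each meridian moves a vector by a multiple of its vanishing cycle.
\item $E_\lambda$ can be identified with $H_{n-1}(F,\bC)$ so that the loop $\gamma=\{g=\varepsilon e^{i\vartheta}\}$ acts as $\lambda^{\pm1}$ times the Milnor monodromy.
\end{itemize}
By the first property, a subrepresentation with nontrivial action contains a vanishing cycle and is all of $E_\lambda$. By the second, $\gamma$ has Jordan blocks of size $n$ for two distinct eigenvalues, so for some eigenvalue other than $1$. Hence $\overline E_\lambda=E_\lambda/E_\lambda^\Pi$ is irreducible, and $\gamma$ has a Jordan block of size $n$ on it.

Fix an ample $A$ and let $L=A^d$. Choose $r\ge3n+1$ such that $g$ is $r$-determined and its Tjurina ideal contains $\fm^{r+1}$. Write $A^d$ as a power of a fixed very ample bundle times a globally generated one. Lemma \ref{lem:grid} then gives $c>0$ such that, for all large $d$, a general set of $m$ points is $r$-free for some $m$ with
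\[
m\ge n,\qquad 2^{(m-2)/4}\ge\exp(cd^n).
\]
Call a local system on $U$ \emph{moderate} if it has rank at most $\exp(cd^n)$ or is unipotent around $\Delta$.

\begin{thm}\label{thm:level}
Let $\bV$ be a moderate irreducible local system of rank greater than one which underlies a complex variation. Then its level is at least $n-1$. If equality holds, then $\bV\cong\chi\otimes\cR(\bL)$ with $\chi$ of rank one.
\end{thm}

\begin{proof}
We may assume that the level is at most $n-1$. Take $x_1,\dots,x_m$ general, and a section $f_g$ with the singularity $g$ at each $x_i$ and no other. The local fundamental group of $U$ at $f_g$ is a product $\Pi_1\times\cdots\times\Pi_m$ of copies of $\Pi$. Choose $f_c$ close to $f_g$, so that $t_i$ and $s_i$ come from $\Pi_i$.

By Propositions \ref{pro:exist} and \ref{pro:tensor}, a twist of $\bV$ has a leading vector $w$ of some type $K$ and is a summand of $\bigotimes_{i=1}^k\cR(\bL_i)$, where $k=|K|\ge1$. Twisting does not change the sizes of Jordan blocks, so we ignore it.

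Restrict to $\prod_{j\in K}\Pi_j$. The vector $w$ is an eigenvector of $\prod_{j\in K}(t_j-1)(s_j-1)$ with eigenvalue $\prod(-q_j)\ne0$. So $\bV$ has a composition factor $Q$ on which every $\Pi_j$, $j\in K$, acts nontrivially.

Use Poincar\'e duality to read \eqref{eq:radon} in homology. The monodromy of $\Pi_j$ is supported in the Milnor ball at $x_j$. So it moves a class in $\cR(\bL_i)$ by a class coming from a sum of copies of $E_{\lambda_i}$, and the other factors $\Pi_{j'}$ fix such classes. Therefore each composition factor of $\cR(\bL_i)$ is either trivial or equal to $\overline E_{\lambda_i}$ for a single factor $\Pi_j$.

There are $k$ tensor factors, and all $k$ groups act nontrivially on $Q$. Hence $Q$ is an external product of $k$ representations $\overline E_\lambda$. The element $(\gamma,\dots,\gamma)$ has a Jordan block of size $k(n-1)+1$ on $Q$. It is the monodromy of a holomorphic punctured disc in $U$. By (H2), the level is at least $k(n-1)$. So $k=1$ and the level is $n-1$.
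\end{proof}

\begin{cor}\label{cor:targets}
Theorem \ref{intro:level} holds. Moreover, every connected finite \'etale cover of $U$ of degree at most $\exp(cd^n)$ is cyclic.
\end{cor}

\begin{proof}
By (H1) and Theorem \ref{thm:level}, a moderate variation of level less than $n-1$ is a sum of variations of rank one. Its period map is then constant. A map to $\cA_h$ is the period map of a variation of rank $2h$ and level one. A map to $\cD/\Gamma$ is the period map of a variation of level two on the Lie algebra of $\Aut(\cD)$. Finally, the permutation representation of a finite cover underlies a variation of level zero. Its image is therefore abelian, and $H_1(U,\bZ)=\bZ$.
\end{proof}

\subsection{Global rigidity}

\begin{thm}\label{thm:rigid}
Let $X$ be simply connected and $d$ large.
\begin{enumerate}
\item Let $\bV$ be a moderate integral variation of level at most $n-1$. On a finite cyclic cover of $U$, $\bV_\bQ$ is the sum of a constant variation and of copies of a Tate twist of $\bH_\bQ$.
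\item Let $\bV$ be a polarized integral variation with the same lattice and Hodge numbers as $\bH$, and with nonconstant period map. Then $\bV\cong\bH\otimes\chi$ for a character $\chi:\pi_1(U)\to\{\pm1\}$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) The group $\pi_1(Y)$ is cyclic of order $\nu$, where $L=L'^{\,\nu}$ with $c_1(L')$ indivisible. So the Radon transforms $\cR_\lambda$ are indexed by the $\nu$th roots of unity. We have $\cR_1=\bH_\bC$. It has level $n-1$, because its $(n-1,0)$-part is $H^0(K_X\otimes L)/H^0(K_X)\ne0$.

For $\lambda\ne1$, $\cR_\lambda$ is an eigenspace in $H^n$ of the cyclic cover $\{v^\nu=f\}$ of $X$. Write $\lambda=e^{2\pi ia/\nu}$ with $0<a<\nu$. In some order, the $(n,0)$ and $(0,n)$ parts of $\cR_\lambda$ have dimensions
\[
h^0(K_X\otimes L'^{\,a}),\qquad h^0(K_X\otimes L'^{\,\nu-a}).
\]
If $1/6\le a/\nu\le5/6$, both powers of $L'$ are numerically $\alpha A$ for some $\alpha\ge d/6$. By Kodaira vanishing and Riemann--Roch, both dimensions are then positive for large $d$. So $\cR_\lambda$ has level $n$.

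Every root of unity of order $N\ge2$ has a Galois conjugate $e^{2\pi ip/N}$ in this range. Take $p=\lfloor N/2\rfloor$ if $N$ is odd or $N=2$. Take $p=N/2-1$ if $4\mid N$, and $p=N/2-2$ otherwise.

By Theorem \ref{thm:level}, each irreducible summand of $\bV_\bC$ is $\chi$ or $\chi\otimes\cR_\lambda$, with $\chi$ of rank one. By (H2), $\chi$ has finite order. The set of summands is stable under $\Aut(\bC)$. If $\lambda\ne1$ occurred, some summand would have level $n$, by the uniqueness in (H1). Hence only $\chi$ and $\chi\otimes\bH_\bC$ occur.

Pass to a cyclic cover on which these characters are trivial. A meridian has eigenvalue $1$ on $\bH_\bC$ with multiplicity at least $\rk\bH-1$. So $\bH_\bC$ is not isomorphic to any nontrivial twist of itself, and it remains irreducible on the cover. Its multiplicity space in $\bV_\bQ$ is a rational Hodge structure. It has level zero, because levels add under tensor product. This proves (1).

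(2) Put $b=\rk\Lambda$. By the proof of (1), $\bV_\bC\cong\chi\otimes\bH_\bC$. The trace of a meridian is rational, so $\chi$ takes values in $\{\pm1\}$. After twisting, $\bV_\bQ\cong\bH_\bQ$. By (H1) this is an isomorphism of variations. By absolute irreducibility, it identifies the polarization of $\bV$ with $\kappa\langle\,,\rangle$ for a positive rational $\kappa$.

Let $\Lambda'\subset\Lambda_\bQ$ be the lattice of $\bV$. Rescale the isomorphism so that $\Lambda'\cap\bQ\delta=\bZ\delta$ for one vanishing cycle $\delta$, and hence for all. Then $\Lambda\subset\Lambda'$. The Picard--Lefschetz formula gives $\langle v,\delta\rangle\delta\in\Lambda'$ for $v\in\Lambda'$, so $\Lambda'\subset\Lambda^\vee$. Since $(\Lambda',\kappa\langle\,,\rangle)$ is isometric to $\Lambda$,
\[
\kappa^b=[\Lambda':\Lambda]^2\le(\disc\Lambda)^2 .
\]
In particular $\kappa$ is an integer.

The lattice $H^{n-1}(X_f,\bZ)/\text{torsion}$ is unimodular. The index of $\Lambda$ in its saturation is at most the order of the torsion of $H_{n-1}(X,\bZ)$. The orthogonal complement of $\Lambda$ contains the image of $H^{n-1}(X,\bZ)$ with finite index, and the form there is $d\int_Xxy\,c_1(A)$. So $|\disc\Lambda|$ grows at most polynomially in $d$, whereas $b\sim d^nA^n$. For large $d$ this forces $\kappa=1$ and $\Lambda'=\Lambda$.
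\end{proof}

A horizontal holomorphic map $U\to\cD_\Lambda/\Aut(\Lambda)$ is the same as a polarized integral variation with the lattice and Hodge numbers of $\bH$. So Theorem \ref{intro:rigid} follows.

\section{Discussions and further questions}\label{sec:discussion}

\subsection{Sharpness}
The two members of a cuspidal pair are conjugate, and they act differently on $\Lambda/3\Lambda$. So $\pi_1(U)$ acts on this finite set through a nonabelian group. The permutation representation has dimension $3^b$, with $b\sim d^nA^n$, and has an irreducible summand of dimension greater than one. This summand underlies a variation of level zero. Hence the bound $\exp(cd^n)$ in Theorem \ref{thm:level} is optimal up to the value of $c$.

The assumption $n\ge2$ enters in Lemmas \ref{lem:codim} and \ref{lem:groups}(2). For $n=1$ the group $\pi_1(U)$ is of braid type, the diagonals of $X^k$ are divisors, and there is no $D_4$ singularity. The Lawrence--Krammer representations of braid groups show the kind of example that then appears.

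\subsection{Problems left open}
Suppose that $X$ is simply connected. By Theorem \ref{thm:main}, the irreducible local systems of rank at most $2^{(m-2)/4}$ are finite in number up to characters, and each is a twist of one of geometric origin. We do not treat larger ranks without the unipotence assumption. The reason is that the method does not control local systems with finite monodromy such as the one above.

\begin{question}
Let $n\ge3$ and $d$ be large. Is every irreducible local system on $U$ a summand of a tensor product of Radon transforms, a character, and a local system with finite monodromy? Is every family of abelian varieties over $U$ isotrivial?
\end{question}

The proof also needs many independent $3$-jets, which cubic forms do not have.

\begin{question}
Does an analogue of Theorem \ref{intro:main} hold for hypersurfaces of fixed degree $d\ge3$ and large dimension?
\end{question}

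\begin{thebibliography}{GGM85}

\bibitem[Bri71]{Bri71} E. Brieskorn, \emph{Die Fundamentalgruppe des Raumes der regul\"aren Orbits einer endlichen komplexen Spiegelungsgruppe}, Invent. Math. \textbf{12} (1971), 57--61.

\bibitem[Bry86]{Bry86} J.-L. Brylinski, \emph{Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques}, Ast\'erisque \textbf{140--141} (1986), 3--134.

\bibitem[CT99]{CT99} J. A. Carlson and D. Toledo, \emph{Discriminant complements and kernels of monodromy representations}, Duke Math. J. \textbf{97} (1999), 621--648.

\bibitem[Del87]{Del87} P. Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in: Discrete groups in geometry and analysis, Progr. Math. 67, Birkh\"auser, 1987, 1--19.

\bibitem[DG81]{DG81} J. L. Dyer and E. K. Grossman, \emph{The automorphism groups of the braid groups}, Amer. J. Math. \textbf{103} (1981), 1151--1169.

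\bibitem[DL81]{DL81} I. Dolgachev and A. Libgober, \emph{On the fundamental group of the complement to a discriminant variety}, in: Algebraic geometry, Lecture Notes in Math. 862, Springer, 1981, 1--25.

\bibitem[DSS26]{DSS26} C. Ding, F. Si and R. Sun, \emph{On the global rigidity of period maps for certain families of varieties}, arXiv:2611.36202.

\bibitem[Far22]{Far22} B. Farb, \emph{Global rigidity of the period mapping}, J. Algebraic Geom. (2022).

\bibitem[Far24]{Far24} B. Farb, \emph{Rigidity of moduli spaces and algebro-geometric constructions}, Surv. Differ. Geom. \textbf{26}, Int. Press, 2024, 31--49.

\bibitem[FH13]{FH13} J. Franks and M. Handel, \emph{Triviality of some representations of $\mathrm{MCG}(S_g)$ in $\mathrm{GL}(n,\bC)$, $\mathrm{Diff}(S^2)$ and $\mathrm{Homeo}(\mathbb T^2)$}, Proc. Amer. Math. Soc. \textbf{141} (2013), 2951--2962.

\bibitem[GGM85]{GGM85} A. Galligo, M. Granger and Ph. Maisonobe, \emph{$\mathcal D$-modules et faisceaux pervers dont le support singulier est un croisement normal}, Ann. Inst. Fourier \textbf{35} (1985), 1--48.

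\bibitem[Giv88]{Giv88} A. B. Givental, \emph{Twisted Picard--Lefschetz formulas}, Funct. Anal. Appl. \textbf{22} (1988), 10--18.

\bibitem[Ion24]{Ion24} A. Ionov, \emph{Fourier transform on the locus of cyclic spectral curves in the Hitchin base}, arXiv:2404.13787.

\bibitem[KK81]{KK81} M. Kashiwara and T. Kawai, \emph{On holonomic systems of microdifferential equations III}, Publ. Res. Inst. Math. Sci. \textbf{17} (1981), 813--979.

\bibitem[Kor23]{Kor23} M. Korkmaz, \emph{Low-dimensional linear representations of mapping class groups}, J. Topol. \textbf{16} (2023), 899--935.

\bibitem[KS90]{KS90} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Grundlehren Math. Wiss. 292, Springer, 1990.

\bibitem[KV14]{KV14} M. Kashiwara and K. Vilonen, \emph{Microdifferential systems and the codimension-three conjecture}, Ann. of Math. \textbf{180} (2014), 573--620.

\bibitem[KW26]{KW26} I. Kim and X. Wan, \emph{Dimensions and rigidity of complex representations of mapping class groups}, arXiv:2612.25682.

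\bibitem[L\"on09]{Lon09} M. L\"onne, \emph{Fundamental groups of projective discriminant complements}, Duke Math. J. \textbf{150} (2009), 357--405.

\bibitem[Loo84]{Loo84} E. Looijenga, \emph{Isolated singular points on complete intersections}, London Math. Soc. Lecture Note Ser. 77, Cambridge Univ. Press, 1984.

\bibitem[Mal73]{Mal73} B. Malgrange, \emph{Letter to the editors}, Invent. Math. \textbf{20} (1973), 171--172.

\bibitem[Mor26]{Mor26} N. H. Morris, \emph{Rigidity for families of abelian varieties over $\cM_{g,n}$}, arXiv:2611.18959.

\bibitem[MT14]{MT14} Y. Matsui and K. Takeuchi, \emph{Motivic Milnor fibers and Jordan normal forms of Milnor monodromies}, Publ. Res. Inst. Math. Sci. \textbf{50} (2014), 207--226.

\bibitem[Sch73]{Sch73} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. \textbf{22} (1973), 211--319.

\bibitem[Ser25]{Ser25} C. A. Serv\'an, \emph{On the uniqueness of the Prym map}, J. Differential Geom. \textbf{131} (2025), 801--830.

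\bibitem[Shi96]{Shi96} I. Shimada, \emph{Picard--Lefschetz theory for the universal coverings of complements to affine hypersurfaces}, Publ. Res. Inst. Math. Sci. \textbf{32} (1996), 835--928.

\bibitem[Sim92]{Sim92} C. T. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES \textbf{75} (1992), 5--95.

\bibitem[SS22]{SS22} C. Sabbah and C. Schnell, \emph{Degenerating complex variations of Hodge structure in dimension one}, arXiv:2206.08166.

\bibitem[Zho26]{Zho26} X. Zhong, \emph{Rigidity of the period map up to finite covers}, arXiv:2608.29351.

\end{thebibliography}

\end{document}
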